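# Monodromy of trigonometric Bethe vectors for all unitary parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kamnitzer and Rybnikov computed the monodromy of the eigenlines of the trigonometric Gaudin model when its Cartan parameter is sufficiently large in a regular direction. We remove this restriction for every simple Lie algebra. Over the compact real form of $\overline M_{n+2}$, the spectrum is simple for every unitary parameter, including singular ones. The monodromy extends to the product of the Weyl group and the extended affine cactus group, and the Weyl group acts by Kashiwara's action on the crystal. Over the split real form we obtain an explicit region, which is optimal for the smallest nontrivial example. We also prove that the spectrum is described completely by opers for every complex parameter.

## 1. Introduction

### Setting

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be a complex simple Lie algebra, with Weyl group $W$ and Chevalley generators $e_i,f_i$. Identify $\mathfrak g$ with $\mathfrak g^*$ by an invariant form that is positive on $\mathfrak h_{\mathbb R}$. Write $\xi_\alpha=\langle\xi,\alpha^\vee\rangle$ and $\xi_i=\xi_{\alpha_i}$. Put
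$$V=V(\lambda_1)\otimes\dots\otimes V(\lambda_n),\qquad B=B(\lambda_1)\otimes\dots\otimes B(\lambda_n),$$
where $V(\lambda)$ is a finite-dimensional irreducible module and $B(\lambda)$ is its crystal. Crystal conventions are those of [KR]. Let $\mu$ be a weight of $V$.

Let $\overline M=\overline M_{n+2}$ be the space of stable rational curves with marked points labelled $0,1,\dots,n,\infty$. Each $C\in\overline M$ defines a commutative Gaudin subalgebra
$$\mathcal A(C)\subset H:=(U\mathfrak g^{\otimes(n+1)})^{\mathfrak g}.$$
For $\theta\in\mathfrak h^*$ there is a representation $\psi_\theta$ of $H$ on $V$ that preserves weight spaces; see (1) below. The trigonometric Gaudin algebra of [IKR] acts as $\psi_\theta(\mathcal A(C))$. We use the notation
$$x=\theta+\rho+\mu/2,\qquad \pi_{x,\mu}=\psi_\theta|_{V_\mu},\qquad T_{x,\mu}(C)=\pi_{x,\mu}(\mathcal A(C)).$$

The real forms $\overline M^{\rm comp}$ and $\overline M^{\rm split}$ are the closures of the configurations $(0,z_1,\dots,z_n,\infty)$ with all $|z_j|=1$ and with all $z_j\in\mathbb R$, respectively. Their $S_n$-equivariant fundamental groups are as follows [IKLPR], [KR, §4].

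- For $\overline M^{\rm comp}$ it is the extended affine cactus group $\widetilde{AC}_n$. It is generated by the cactus generators $s_{jk}$, $1\le j<k\le n$, and a rotation $r$.
- For $\overline M^{\rm split}$ it is the mirabolic cactus group $MC_n$. It is generated by the $s_{jk}$ and elements $t_1,\dots,t_{n-1}$.

These groups permute the $\lambda_j$, so monodromy statements refer to the union over all orderings.

### Previous results

Ilin, Kamnitzer and Rybnikov [IKR, Theorem 1.3] proved simplicity of the spectrum over $\overline M^{\rm comp}$ for *generic* unitary $\theta$. They proved it over $\overline M^{\rm split}$ for *generic, sufficiently dominant* real $\theta$. Their cyclicity theorem [IKR, Proposition 8.8] covers $\theta=\chi/\varepsilon$, with $\chi$ regular and $\varepsilon$ outside an unspecified finite set.

Building on [HKRW], Kamnitzer and Rybnikov [KR, Theorem 1.3] computed the monodromy of the inhomogeneous and trigonometric models in terms of $B$. Their trigonometric results, stated precisely in [KR, Theorems 7.6 and 7.7], require $\theta=\chi/\varepsilon+\mathrm{const}$, with $\chi$ regular and $|\varepsilon|$ below an unspecified bound.

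The description of the spectrum by opers is known for the inhomogeneous model [FFRy] and the homogeneous model [R3]. The introduction of [IKR] presents the trigonometric case as open.

More is known for $\mathfrak{sl}_2$ [EFK, §5], and for the special type A modules that are dual to XXX chains [MTV, KMR]. I claim no novelty where the results below overlap with those cases.

### New results

For a root $\alpha$, define the finite set
$$J_\alpha(\mu)=\Big\{\tfrac12|\mu_\alpha|+k\ :\ k\in\mathbb Z_{\ge1},\ \text{both }\mu\pm k\alpha\text{ are weights of }V\Big\}.$$
Note that $J_{w\alpha}(w\mu)=J_\alpha(\mu)=J_{-\alpha}(\mu)$.

**Theorem A (cyclicity).** Let $x\in\mathfrak h^*$ satisfy $-x_\alpha\notin J_\alpha(\mu)$ for every positive root $\alpha$. Then $T_{x,\mu}(C)$ has a cyclic vector in $V_\mu$ for every $C\in\overline M(\mathbb C)$.

**Theorem B (compact form).**

1. For every $x\in\sqrt{-1}\,\mathfrak h_{\mathbb R}$ and every $C\in\overline M^{\rm comp}$, the algebra $T_{x,\mu}(C)$ has simple spectrum. Its eigenlines form a covering of $\sqrt{-1}\,\mathfrak h_{\mathbb R}\times\overline M^{\rm comp}$.
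2. For such $x$ and $C$, the joint eigenvalues of $\mathcal A(C)$ at $(x,\mu)$ and $(wx,w\mu)$ coincide for all $w\in W$. Hence $W$ acts on the union of these coverings over $\mu$, and $W\times\widetilde{AC}_n$ acts on the fibre over $x=0$ and the base curve.
3. This fibre has a weight-preserving bijection with $B$ under which the $s_{jk}$ act by crystal commutors, $r$ rotates the factors, and $W$ acts by Kashiwara's action. That is, for $b$ of weight $\mu$,
$$s_ib=\tilde f_i^{\,\mu_i}b\quad(\mu_i\ge0),\qquad s_ib=\tilde e_i^{\,-\mu_i}b\quad(\mu_i\le0).$$

For the split form, put
$$R_\mu=\{x\in\mathfrak h_{\mathbb R}:\ |x_\alpha|>\max J_\alpha(\mu)\text{ whenever }J_\alpha(\mu)\ne\emptyset\}.$$
Its components are convex. Let $R_\mu^-$ be the component containing the very antidominant $x$.

**Theorem C (split form).** The algebra $T_{x,\mu}(C)$ has simple spectrum for every $x\in R_\mu$ and every $C\in\overline M^{\rm split}$. For $x\in R^-_\mu$, the fibre of the eigenline covering is $B_\mu$. The $s_{jk}$ act by crystal commutors, and $t_j$ transposes the factors $j$ and $j+1$. For $x\in w^{-1}R^-_{w\mu}$ the same holds with $B_{w\mu}$, and these sets cover $R_\mu$.

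For distinct $z_1,\dots,z_n\in\mathbb C^\times$, let $\mathrm{Op}_\theta(z)$ be the scheme of ${}^LG$-opers on $\mathbb P^1$ satisfying the following conditions:

- they have regular singularities at $0,z_1,\dots,z_n,\infty$ and no other singularities;
- the residue at $0$ is $-\theta-\rho$ modulo $W$;
- at $z_j$ the residue is $-\lambda_j-\rho$ modulo $W$, and the monodromy is trivial.

**Theorem D (completeness).** For every $\theta\in\mathfrak h^*$, the scheme $\mathrm{Op}_\theta(z)$ is finite of length $\dim V$. Its points, counted with multiplicity, are exactly the joint eigenvalues of the trigonometric Gaudin algebra on $V$, counted with algebraic multiplicity.

Theorems B and C strengthen parts (3) and (2) of [KR, Theorem 1.3]. Part (1) of that theorem, on the inhomogeneous model, is an input here.

**Example (sharpness of Theorem C).** Take $\mathfrak g=\mathfrak{sl}_2$, $V=\mathbb C^2\otimes\mathbb C^2$ and $\mu=0$, and identify $x$ with $x_\alpha$. Let $\Omega$ be the Casimir tensor of the trace form, and put $c=z_1/(z_1-z_2)$. By (1), the Hamiltonian $\Omega^{(01)}+c\,\Omega^{(12)}$ acts, up to an additive scalar, by
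$$\begin{pmatrix}x/2&c\\ c-1&-x/2\end{pmatrix}.$$
This matrix is nonzero, and its square is the scalar $x^2/4+c(c-1)$. For real $x$ with $|x|\le1$, it is nilpotent for some real $c$. So in this example $R_0=\{|x|>1\}$ is exactly the set of real parameters with simple spectrum over all of $\overline M^{\rm split}$.

The papers [IKR, KR] write the unitary locus with a different constant shift of $\theta$. We derive our shift in Lemma 6 and use none of their spectral results on the trigonometric model.

**Method.** We replace singular vectors by Whittaker vectors in the sense of Kostant [Ko]. The Whittaker character can be rescaled by conjugation *without changing $\theta$*. This allows the degeneration to a principal nilpotent, an idea from [FFRy], to be applied at each fixed $\theta$. Semisimplicity comes from the principal series of the complex group.

## 2. Results that we quote

Write $y[-m]=y\otimes t^{-m}$, and let $y^{(j)}$ denote $y$ in the $j$-th tensor factor. Let $\Delta_I$ be the diagonal embedding into the factors indexed by $I$.

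**(F1) Gaudin algebras** ([FFR], [R1]; see [KR, §6.1]). The Feigin–Frenkel centre $\mathfrak z\subset U(t^{-1}\mathfrak g[t^{-1}])$ is the endomorphism algebra of the vacuum module at the critical level. It is graded by $\deg y[-m]=m$. It is also the centralizer of $\sum_a y_a[-1]y^a[-1]$, where $y_a,y^a$ are dual bases.

For any $u\notin\{z_j\}$, the algebra $\mathcal A_\chi(z)$ is the image of $\mathfrak z$ under
$$y[-m]\mapsto\sum_j\frac{y^{(j)}}{(u-z_j)^m}+\delta_{m1}\chi(y).$$
For $\chi=0$ this is $\mathcal A(z)$, which is unchanged by affine transformations of $z$. We write $S(u;z)$ for the image of $S\in\mathfrak z$ in that case. The one-point algebra $\mathcal A_\chi\subset U\mathfrak g$ contains the centre of $U\mathfrak g$, and $\mathcal A_{c\chi}=\mathcal A_\chi$ for $c\neq0$.

**(F2) Stable curves** ([R2], [R3]; see [KR, Theorems 6.4–6.7]). The family $\mathcal A(z)$ extends to stable curves, and each piece of its PBW filtration varies continuously in a Grassmannian.

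Suppose $C$ is obtained by attaching a curve $C_I$, carrying the marked points in $I$, to a marked point of $C'$. Then $\mathcal A(C)$ is generated by $\mathcal A(C_I)$ and the image of $\mathcal A(C')$ under $\Delta_I$. The algebra $\mathcal A(C_I)$ has a cyclic vector in each space $\operatorname{Hom}_{\mathfrak g}(V(\lambda),\bigotimes_{j\in I}V(\lambda_j))$. It has simple spectrum there if $C_I$ and its marked points are real.

**(F3) Principal nilpotents** ([FFRy, Theorem B]). If $f$ is a principal nilpotent, then $V(\lambda)$ is a cyclic $\mathcal A_f$-module.

**(F4) Crystals** ([HKRW, §§10–12, Theorem 12.3]). Fix a regular dominant $\chi\in\mathfrak h_{\mathbb R}$. Then $\mathcal A_\chi$ has simple spectrum on $V(\lambda)$. Let $\chi^i$ be dominant and orthogonal to $\alpha_i$, but to no other simple root. Then $\mathcal A_{\chi^i}$ commutes with $\mathfrak h,e_i,f_i$ and has simple spectrum on each weight space.

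Transport an eigenline along the segment from $\chi$ to $\chi^i$, apply $e_i$ or $f_i$, and transport back. These operations make the eigenlines of $\mathcal A_\chi$ into the crystal $B(\lambda)$.

**(F5) Inhomogeneous monodromy** ([KR, Theorem 7.2 and Corollary 7.3, with Theorem 4.3 and §5]). Let $C^\flat=(1,2,\dots,n,\infty)\in\overline M_{n+1}(\mathbb R)$. Let $X_\lambda$ be the set of eigenlines of $\mathcal A(C^\flat)$ in $\operatorname{Hom}_{\mathfrak g}(V(\lambda),V)$.

The family $\mathcal A_\chi(-s,-2s,\dots,-ns)$ extends to $s\in[0,\infty]$ and has simple spectrum on $V$ throughout. At $s=\infty$ it is $\mathcal A_\chi^{\otimes n}$. At $s=0$ it is generated by $\Delta(\mathcal A_\chi)$ and $\mathcal A(C^\flat)$. Transport from $\infty$ to $0$ is an isomorphism of crystals
$$\Psi:B\longrightarrow\bigsqcup_\lambda X_\lambda\times B(\lambda).$$
It intertwines the commutor action of the cactus group on $B$ with the monodromy of $\overline M_{n+1}(\mathbb R)$ on the sets $X_\lambda$.

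Two further facts about opers are stated in §7.

We also use the following elementary notion. A sequence of commutative subalgebras $T_k\subset\operatorname{End}N$, with $N$ finite-dimensional, *approaches* an algebra $T$ if every element of $T$ is a limit of elements of the $T_k$. It suffices to check this on generators of $T$.

If $T$ has a cyclic vector, then so does $T_k$ for large $k$. If $T$ has simple spectrum, then so does $T_k$ for large $k$, and the eigenlines converge. To see the latter, approximate one element of $T$ with distinct eigenvalues.

## 3. The Whittaker deformation

Let $M(\theta)$ be the Verma module of highest weight $\theta$, and let $M^-(-\theta)$ be the Verma module of lowest weight $-\theta$. Let $Y_\theta$ be the full linear dual of $M^-(-\theta)$. Evaluation at the lowest weight vector defines $\mathrm{ev}:Y_\theta\otimes V\to V$.

Let $\eta$ be a character of $\mathfrak n_+$. We regard $\theta$ and $\eta$ as elements of $\mathfrak g^*$, extended by zero on the other summands. Since $M^-(-\theta)$ is free of rank one over $U\mathfrak n_+$, each $v\in V$ has a unique lift $\hat v\in Y_\theta\otimes V$ such that
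$$\mathrm{ev}(\hat v)=v,\qquad y\hat v=\eta(y)\hat v\quad(y\in\mathfrak n_+).$$

For $a\in U\mathfrak g^{\otimes(n+1)}$, put $\psi_{\theta,\eta}(a)v=\mathrm{ev}(a\hat v)$. The algebra $H$ preserves the space of lifts, so $\psi_{\theta,\eta}$ restricts to a representation of $H$.

For $b\in U\mathfrak b_-$, $y_1,\dots,y_k\in\mathfrak n_+$ and $c\in U\mathfrak g^{\otimes n}$, the definitions give
$$\psi_{\theta,\eta}(b\,y_1\cdots y_k\otimes c)=\theta(b)\,c\,(\eta(y_k)-y_k)\cdots(\eta(y_1)-y_1).\tag{1}$$
On the right, the $y_l$ act diagonally on $V$. The case $\eta=0$ is the map $\psi_\theta$ of [KR, §6.3]. Formula (1) has two consequences.

**Triangularity.** For $a\in H$, the coefficient of $\prod_i\eta(e_i)^{k_i}$ in $\psi_{\theta,\eta}(a)$ is an operator of weight $-\sum k_i\alpha_i$. So $\psi_{\theta,\eta}$ is triangular with respect to weights, and its diagonal part is $\psi_\theta$. Moreover, for $\varepsilon>0$,
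$$\psi_{\theta,\eta/\varepsilon}(a)=\varepsilon^{\rho^\vee}\,\psi_{\theta,\eta}(a)\,\varepsilon^{-\rho^\vee}.\tag{2}$$

**Limit rule.** Suppose that, along a sequence, $\varepsilon\to0$ in $\mathbb C^\times$ and $\varepsilon(\theta+\eta)\to\xi$ in $\mathfrak g^*$. By (1) and the PBW theorem, for any $y_1,\dots,y_k\in\mathfrak g$,
$$\varepsilon^k\,\psi_{\theta,\eta}(y_1\cdots y_k\otimes c)\longrightarrow\xi(y_1)\cdots\xi(y_k)\,c.\tag{3}$$
Thus, in the limit, $\varepsilon y^{(0)}$ may be replaced by the scalar $\xi(y)$.

Let $z_{l/j}:\overline M\to\mathbb P^1$ be the cross-ratio that equals $z_l/z_j$ on smooth curves $(0,z_1,\dots,z_n,\infty)$.

**Lemma 1.** In the situation of (3), let $C\in\overline M$ also vary along the sequence. Suppose $j\in I\subset\{1,\dots,n\}$, and that
$$z_{l/j}(C)=1\quad(l\in I),\qquad \frac{\varepsilon}{1-z_{l/j}(C)}\to0\quad(l\notin I).$$
Then the algebras $\psi_{\theta,\eta}(\mathcal A(C))$ approach the image of $\Delta_I(\mathcal A_\xi)$.

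*Proof.* Let $S\in\mathfrak z$ be homogeneous. By continuity from smooth curves, $\mathcal A(C)$ contains
$$\varepsilon^{\deg S}\,S(1+\varepsilon;\,0,z_{1/j},\dots,z_{n/j}),$$
where a point at infinity contributes zero. This is the image of $S$ under
$$y[-m]\mapsto\frac{\varepsilon^m y^{(0)}}{(1+\varepsilon)^m}+\Delta_I(y)+\sum_{l\notin I}\Big(\frac{\varepsilon}{1+\varepsilon-z_{l/j}}\Big)^m y^{(l)}.$$
By (3), its action tends to the image of $S$ under $y[-m]\mapsto\delta_{m1}\xi(y)+\Delta_I(y)$. These images span $\Delta_I(\mathcal A_\xi)$. ∎

**Proposition 2.** Suppose $\eta(e_i)\ne0$ for all $i$. Then $\psi_{\theta,\eta}(\mathcal A(C))$ has a cyclic vector in $V$ for every $\theta$ and every $C\in\overline M(\mathbb C)$.

*Proof.* Consider the chain of components of $C$ joining $0$ to $\infty$. Partition $\{1,\dots,n\}$ into classes by the relation $z_{l/j}(C)=1$. Each class $I$ is either a single marked point on the chain, or the set of marked points of a curve $C_I$ attached to the chain.

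Keep $\theta$ and $C$ fixed, and let $\varepsilon\to0$. By Lemma 1 and (F2), the algebras $\psi_{\theta,\eta/\varepsilon}(\mathcal A(C))$ approach $\bigotimes_I T_I$, where $T_I$ is generated by $\Delta_I(\mathcal A_\eta)$ and $\mathcal A(C_I)$. For a singleton $I$ the second algebra is omitted. Decompose
$$V_I:=\bigotimes_{j\in I}V(\lambda_j)=\bigoplus_\lambda\operatorname{Hom}_{\mathfrak g}(V(\lambda),V_I)\otimes V(\lambda).$$
The algebra $T_I$ contains the projections onto the summands, because it contains the diagonal centre. Since $\eta$ is a principal nilpotent, (F2) and (F3) show that each summand is cyclic.

Therefore $\bigotimes_I T_I$ has a cyclic vector, and so does $\psi_{\theta,\eta/\varepsilon}(\mathcal A(C))$ for small $\varepsilon$. By (2), this last algebra is conjugate to $\psi_{\theta,\eta}(\mathcal A(C))$. ∎

**Lemma 3.** Put $\zeta=\theta+\mu+\rho=x+\mu/2$. If $\operatorname{Re}\zeta_i\ge0$ for all $i$, then $\pi_{x,\mu}$ is a quotient of the $H$-module $\psi_{\theta,\eta}$.

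*Proof.* By triangularity, $Q=V/\bigoplus_{\mu'\not\ge\mu}V_{\mu'}$ is a quotient module, and it contains $\pi_{x,\mu}$ as a submodule.

The diagonal quadratic Casimir is central in $H$. Under $\psi_\theta$ it acts on $V_{\mu+\beta}$ by $(\zeta+\beta,\zeta+\beta)-(\rho,\rho)$, because for $\eta=0$ the lifts are singular vectors of weight $\theta+\mu+\beta$. If $\beta$ is a nonzero sum of positive roots, then
$$\operatorname{Re}\big(2(\zeta,\beta)+(\beta,\beta)\big)>0.$$
So $V_\mu$ is a full generalized eigenspace of the Casimir in $Q$. It is therefore a direct summand of $Q$. ∎

## 4. Intertwiners and the proof of Theorem A

For a root $\alpha$, define $K_\alpha(x)\in\operatorname{End}V_\mu$ as follows. On the part of $V_\mu$ lying in $\mathfrak{sl}_2(\alpha)$-modules of highest weight $|\mu_\alpha|+2k$, it is the scalar
$$\prod_{l=1}^k\frac{x_\alpha+|\mu_\alpha|/2+l}{x_\alpha-|\mu_\alpha|/2-l}.$$
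This operator is defined and invertible when $\pm x_\alpha\notin J_\alpha(\mu)$. Put $\dot s_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$.

The operators in the next lemma are the dynamical Weyl group operators of [TV, EV], up to scalars. We include the computation to fix the normalization.

**Lemma 4.** If $\pm x_i\notin J_{\alpha_i}(\mu)$, then $N_i=\dot s_iK_{\alpha_i}(x)$ is an isomorphism of $H$-modules $\pi_{x,\mu}\to\pi_{s_ix,s_i\mu}$.

*Proof.* We may assume $\mu_i\ge0$, since the other case follows by taking inverses. The intertwining identity is rational in $\theta$, so we may also take $\theta$ integral and very dominant. Put $p=\theta_i+1$ and $q=p+\mu_i$.

The natural map $M(\theta)\to Y_\theta$ is then bijective on the weight spaces involved. So for $v\in V_\mu$ and $\eta=0$, we may regard $\hat v$ as a singular vector of $M(\theta)\otimes V$. If $m_\theta$ is the highest weight vector, the equation $e_i\hat v=0$ shows that the component of $\hat v$ in $\mathbb C[f_i]m_\theta\otimes V$ is
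$$\sum_{l\ge0}c_l\,f_i^{\,l}m_\theta\otimes e_i^{\,l}v,\qquad c_l=\frac{(-1)^l}{l!\,(p-1)\cdots(p-l)}.$$

Let $M'\cong M(s_i(\theta+\rho)-\rho)$ be the submodule generated by $f_i^pm_\theta$. The vector $f_i^q\hat v$ is singular. It lies in $M'\otimes V$, because $f_i$ acts locally nilpotently on $(M(\theta)/M')\otimes V$. Let $v'$ be the coefficient of $f_i^pm_\theta$ in it. Since $H$ commutes with $f_i$, the map $v\mapsto v'$ intertwines $\pi_{x,\mu}$ with $\pi_{s_ix,s_i\mu}$.

Suppose $v$ lies in an $\mathfrak{sl}_2$-module of highest weight $\mu_i+2k$. Then
$$v'=\sum_l\binom q{p-l}c_l\,f_i^{\mu_i+l}e_i^{\,l}v=\binom qp\,{}_3F_2\!\left({-k,\ k+\mu_i+1,\ -p\atop \mu_i+1,\ 1-p};1\right)f_i^{\mu_i}v.$$
By the Pfaff–Saalschütz formula, the ${}_3F_2$ equals
$$\frac{(-1)^k\,k!\,\mu_i!}{(k+\mu_i)!}\prod_{l=1}^k\frac{q+l}{p-l}.$$
Also $\dot s_iv=\frac{(-1)^kk!}{(k+\mu_i)!}f_i^{\mu_i}v$, while $q=x_i+\mu_i/2$ and $p=x_i-\mu_i/2$. Hence $v'=(q!/p!)\,N_iv$. ∎

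**Proof of Theorem A.** Put $\zeta=x+\mu/2$. We use induction on the number of positive roots $\alpha$ with $\operatorname{Re}\zeta_\alpha<0$. If there are none, apply Proposition 2 and Lemma 3.

Otherwise choose $i$ with $\operatorname{Re}\zeta_i<0$. By hypothesis, $-x_i\notin J_{\alpha_i}(\mu)$. Also $x_i\notin J_{\alpha_i}(\mu)$, since otherwise $\zeta_i\ge1$. Lemma 4 gives $\pi_{x,\mu}\cong\pi_{s_ix,s_i\mu}$.

The pair $(s_ix,s_i\mu)$ again satisfies the hypothesis. For $\alpha_i$ we have just checked this, and $s_i$ permutes the other positive roots. The number of offending roots has dropped by one, which completes the induction. ∎

## 5. Hermitian forms and simple spectrum

Let $*$ be the antilinear anti-involution of $U\mathfrak g$ with $e_i^*=f_i$, applied factorwise to tensor powers. Give $V$ its standard positive Hermitian form, for which $y^\dagger=y^*$.

Add a tensor factor labelled $\infty$. By the PBW theorem,
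$$H=(U\mathfrak g^{\otimes(n+2)})^{\mathfrak g}/\mathcal I,$$
where $\mathcal I$ consists of the invariants in the left ideal generated by the diagonal $\mathfrak g$. Since $\mathfrak g$ is semisimple, the right ideal has the same invariants. Exchanging the factors $0$ and $\infty$ gives an involution $\sigma$ of $H$ that commutes with $*$.

**Lemma 5.** If $C\in\overline M^{\rm split}$, then $\mathcal A(C)^*=\mathcal A(C)$. If $C\in\overline M^{\rm comp}$, then $\sigma(\mathcal A(C)^*)=\mathcal A(C)$.

*Proof.* By (F2) it suffices to treat smooth curves. The centralizer description in (F1) shows that $\mathfrak z$ is stable under the antipode and under the antilinear anti-involution $y[-m]\mapsto y^*[-m]$. Thus $\mathcal A(z)^*=\mathcal A(\bar z)$, which proves the first claim.

Next we check that, in any coordinate in which all $n+2$ points are finite, the image of $\mathcal A(z_0,\dots,z_n,z_\infty)$ in $H$ is $\mathcal A(C)$. This follows from the construction in [FFR] and [F, §2], which we recall.

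Put the critical vacuum module $\mathbb V_u$ at an unmarked point $u$. Let $\mathfrak g\otimes\mathcal O(\mathbb P^1\setminus u)$ act on $\mathbb V_u\otimes U\mathfrak g^{\otimes(n+2)}$, by evaluation at the marked points on the second factor. The coinvariants are $U\mathfrak g^{\otimes(n+2)}/\Delta(\mathfrak g)U\mathfrak g^{\otimes(n+2)}$.

The orbit of the class of $1$ under $\operatorname{End}\mathbb V_u$ is defined without a coordinate. In a coordinate, it is the image of $\mathfrak z$ under the antipode followed by $y[-m]\mapsto\sum_j y^{(j)}/(z_j-u)^m$, where a point at infinity contributes zero. Comparing two coordinates gives the assertion.

For $C\in\overline M^{\rm comp}$, choose a coordinate with $z_1,\dots,z_n$ real and $z_\infty=\bar z_0$. Then $\mathcal A(z_0,\dots,z_n,z_\infty)$ is stable under $a\mapsto\sigma(a^*)$. ∎

**Lemma 6.** Let $\dot w_0$ be a lift of the longest element of $W$. For $a\in H$,
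$$\dot w_0\,\pi_{x,\mu}(\sigma a)=\pi_{-w_0x,\,w_0\mu}(a)\,\dot w_0,\tag{4}$$
$$\pi_{x,\mu}(a)^\dagger=\pi_{-\bar x,\,\mu}(\sigma a^*).\tag{5}$$

*Proof.* Let $Z=(M^-(-\theta)\otimes M(\theta+\mu))^*$, with its two factors placed at $0$ and $\infty$. Then $H$ acts on $(Z\otimes V)^{\mathfrak g}$. This space is the space of singular vectors of weight $\theta+\mu$ in $Y_\theta\otimes V$. Evaluation on the two generating vectors therefore identifies it with $\pi_{x,\mu}$.

Exchange the two Verma modules and twist everything by $\dot w_0$. We obtain the same construction with $\theta'=-w_0(\theta+\mu)$ and $\mu'=w_0\mu$, so $x'=-w_0x$. The twist fixes $H$ pointwise, and (4) follows.

For (5), let $G$ be the simply connected complex group, regarded as a real group. Let $G_c$ be its compact form, with Lie algebra $\{y:y^*=-y\}$, and let $\mathsf B_-$ be the lower Borel subgroup. Define a character $\omega_x$ of $\mathsf B_-$ by
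$$d\omega_x(h)=\theta(h)+(\theta+\mu)(h^*)\qquad(h\in\mathfrak h).$$
This differential equals $-\mu$ on $\sqrt{-1}\,\mathfrak h_{\mathbb R}$ and $2x-2\rho$ on $\mathfrak h_{\mathbb R}$. Consider the principal series
$$P_x=\{\varphi\in C^\infty(G):\varphi(bg)=\omega_x(b)\varphi(g)\text{ for }b\in\mathsf B_-\}.$$

Split the right derivative along $y\in\mathfrak g$ into its complex-linear and antilinear parts, written $y^{(0)}-(y^*)^{(\infty)}$. This defines two commuting actions of $\mathfrak g$. Their diagonal is the complexified action of $G_c$. We have
$$(y^{(0)}\varphi)(1)=\theta(y)\varphi(1)\quad(y\in\mathfrak b_-),\qquad (y^{(\infty)}\varphi)(1)=-(\theta+\mu)(y)\varphi(1)\quad(y\in\mathfrak b_+).$$
So evaluation at $1$ induces a $\mathfrak g\oplus\mathfrak g$-map $P_x\to Z$. By the Iwasawa decomposition, $F\mapsto F(1)$ is a bijection $(P_x\otimes V)^{G_c}\to V_\mu$. It therefore identifies the action of $H$ with $\pi_{x,\mu}$.

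The character $\omega_x\overline{\omega_{-\bar x}}$ is trivial on the compact torus and has differential $-4\rho$ on $\mathfrak h_{\mathbb R}$. This is the character defining densities on $\mathsf B_-\backslash G$. Hence $\int_{G_c}\varphi\,\overline{\varphi'}$ is a $G$-invariant pairing between $P_x$ and $P_{-\bar x}$.

For this pairing, the adjoint of $y^{(0)}$ is $(y^*)^{(\infty)}$. So the adjoint of $a$ is $\sigma a^*$. On $G_c$-invariant $V$-valued functions, the pairing is $\langle F(1),F'(1)\rangle$. This proves (5). ∎

**Proposition 7.** The algebra $T_{x,\mu}(C)$ has simple spectrum for $(x,C)$ in $\sqrt{-1}\,\mathfrak h_{\mathbb R}\times\overline M^{\rm comp}$ and in $R_\mu\times\overline M^{\rm split}$. The eigenlines form coverings of these two spaces.

*Proof.* Theorem A applies in both cases. A diagonalizable commutative algebra with a cyclic vector has simple spectrum. So it suffices to find a positive Hermitian form for which $T_{x,\mu}(C)$ is closed under adjoints.

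In the compact case $-\bar x=x$. The standard form then works, by (5) and Lemma 5.

Now let $x\in R_\mu$. Compose the intertwiners of Lemma 4 along a reduced word for $w_0$. Write the result as $\dot w_0Q(x)$, where $\dot w_0$ is the corresponding product of the $\dot s_i$. Then $Q(x)$ is an ordered product of the operators $K_\alpha(x)$, $\alpha>0$. It is rational in $x$, it is invertible with real determinant on $R_\mu$, and $Q(sx)\to1$ as $s\to+\infty$. The ray $\{sx:s\ge1\}$ stays in $R_\mu$.

By (4) and (5),
$$Q(x)\,\pi_{x,\mu}(a^*)=\pi_{x,\mu}(a)^\dagger\,Q(x).\tag{6}$$
Taking adjoints shows that $Q^\dagger$ satisfies the same identity. So $Q^{-1}Q^\dagger$ commutes with $\pi_{x,\mu}(H)$.

For very dominant integral $\theta$, we have $\pi_{x,\mu}\cong\operatorname{Hom}_{\mathfrak g}(V(\theta+\mu),V(\theta)\otimes V)$. This module is irreducible, because $H$ surjects onto $\operatorname{End}_{\mathfrak g}(V(\theta)\otimes V)$. Such $\theta$ are Zariski dense, so $Q^{-1}Q^\dagger$ is scalar throughout $R_\mu$.

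This scalar operator has determinant $1$, so it is locally constant. It tends to $1$ along rays, so $Q^\dagger=Q$. An invertible Hermitian family tending to $1$ along a ray is positive definite on that ray. By (6) and Lemma 5, the form $\langle Q(x)\cdot,\cdot\rangle$ has the required property.

Finally, (F2) and (1) show that $T_{x',\mu}(C')$ approaches $T_{x,\mu}(C)$ as $(x',C')\to(x,C)$. So the eigenlines vary continuously. ∎

In particular, for $C\in\overline M^{\rm comp}$, the Gaudin algebra has simple spectrum on $(P\otimes V)^{G_c}$ for *every* unitary principal series representation $P$ of $G$.

## 6. Monodromy: proofs of Theorems B and C

We treat the two real forms together. Put $\kappa=\sqrt{-1}$ in the compact case and $\kappa=1$ in the split case. With $\chi$ as in (F4), set
$$\varepsilon=\kappa\tau,\qquad x(\tau)=-\chi/\varepsilon\qquad(0<\tau\le\tau_0).$$
For small $\tau_0$, this ray lies in $\sqrt{-1}\,\mathfrak h_{\mathbb R}$ or in $R^-_\mu$, respectively. Along it, $-\varepsilon\theta\to\chi$ as $\tau\to0$.

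Let $\gamma(\delta)$ be the curve with $z_j=e^{\kappa j\delta}$, for $0<\delta\le\delta_0=2\pi/n$. The base curve is $C_0=\gamma(\delta_0)$. In the compact case it is the base point of [KR]. In the split case it lies in the same open chamber as their base point.

### Step 1: labels, and the elements $r$ and $t_j$

Let $U$ be the open set of real curves with $z_{l/j}\ne1$ for all $l\neq j$. Apply Lemma 1 with singletons $I$. If $\tau\to0$ and $C$ converges in $U$, then $T_{x(\tau),\mu}(C)$ approaches $\mathcal A_\chi^{\otimes n}|_{V_\mu}$. By (F4), the eigenlines of this algebra are pure tensors labelled by $B_\mu$.

Taking $C=C_0$ labels the eigenlines at $(x(\tau),C_0)$ by $B_\mu$. The sets $\sqrt{-1}\,\mathfrak h_{\mathbb R}$ and $R_\mu^-$ are convex. So by Proposition 7 the labelling extends uniquely to all $x$ in them, and the monodromy in $C$ is independent of $x$.

Over $U$, the covering extends to $\tau=0$, where the eigenlines do not depend on $C$. Hence an element of the equivariant fundamental group represented by a permutation and a path inside $U$ acts by that permutation of factors.

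The element $r$ is represented by the long cycle and the constant path at $C_0$. The element $t_j$ is represented by the transposition $(j,j+1)$ and a path in $U$ [KR, §4.4]. Both therefore act as claimed.

### Step 2: transport to the boundary

Let $D\cong\overline M_{n+1}(\mathbb R)$ consist of the curves obtained by attaching a real curve $C'$, carrying the points $1,\dots,n$, to the point $1$ of $(\mathbb P^1;0,1,\infty)$. It lies in both real forms. The limit $\gamma(0)$ is its point $C'=C^\flat$.

Formula (1) is functorial in the module $V$. So by (F2), the eigenlines over $D$ are the lines
$$\ell\otimes L\subset\operatorname{Hom}_{\mathfrak g}(V(\lambda),V)\otimes V(\lambda)_\mu.\tag{7}$$
Here $\ell$ is an eigenline of $\mathcal A(C')$, and $L$ is an eigenline of the trigonometric algebra for $n=1$. Step 1 with $n=1$ labels the lines $L$ by $B(\lambda)_\mu$. The fibre over $\gamma(0)$ is thus $\bigsqcup_\lambda X_\lambda\times B(\lambda)_\mu$.

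**Lemma 8.** Transport along $\gamma$ from $C_0$ to $\gamma(0)$ is the map $\Psi$ of (F5).

*Proof.* Take the rectangle $[0,\delta_0]\times[0,\tau_0]$ and replace its corner $(0,0)$ by the interval of slopes $s=\delta/\tau\in[0,\infty]$. The result is a closed disc. Assign algebras acting on $V_\mu$ to its points as follows:

- where $\tau>0$, take $T_{x(\tau),\mu}(\gamma(\delta))$;
- on the interval of slopes, take the family in (F5);
- on the rest of the side $\tau=0$, take $\mathcal A_\chi^{\otimes n}$.

All these algebras have simple spectrum. To show that the eigenlines vary continuously, it suffices to consider sequences with $\delta,\tau>0$ and $\tau\to0$.

If $\delta/\tau\to\infty$, Lemma 1 applies with singletons $I$, because $|1-z_l/z_j|\ge\mathrm{const}\cdot\delta$ for $l\ne j$.

Suppose $\delta/\tau\to s<\infty$. Apply the affine map $z\mapsto(1-z)/\varepsilon$. It sends $0$ to $\varepsilon^{-1}$, and it sends $z_j$ to a point $w_j$ with $w_j\to-js$. For a fixed $u\notin\mathbb R$, the Gaudin algebra is the image of $\mathfrak z$ under
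$$y[-m]\mapsto\frac{(-\varepsilon)^my^{(0)}}{(1-\varepsilon u)^m}+\sum_j\frac{y^{(j)}}{(u-w_j)^m}.$$
By (3), the algebras approach $\mathcal A_\chi(-s,\dots,-ns)$ if $s>0$, and they approach $\Delta(\mathcal A_\chi)$ if $s=0$.

When $s=0$, we also have $\delta\theta\to0$. Apply (3) with $\kappa\delta$ in place of $\varepsilon$. For homogeneous $S$, the action of
$$(\kappa\delta)^{\deg S}\,S(1+\kappa\delta u;\,0,z_1,\dots,z_n)$$
tends to $S(u;1,\dots,n)$. So the algebras approach $\mathcal A(C^\flat)$ as well.

The eigenlines therefore form a covering of the disc, which must be trivial. Compare the two boundary paths from $(\delta_0,0)$ to the point $s=0$. One gives transport along $\gamma$ in our labels, and the other gives $\Psi$. ∎

### Step 3: the elements $s_{jk}$

The path $\gamma$ lies in the closure of the base chamber. So conjugation by $\gamma$ takes the standard cactus generators of $\pi_1^{S_n}(D)$ to the generators $s_{jk}$: each crosses the wall where the points $j,\dots,k$ collide. See also [KR, Proposition 4.8 and Remark 4.12].

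Monodromy inside $D$ moves only the factor $\ell$ in (7). By Lemma 8 and (F5), the $s_{jk}$ act on $B$ by crystal commutors.

This proves Theorem C on $R^-_\mu$. Every component of $R_\mu$ contains a regular $x$. Choose $w$ with $wx$ antidominant; then the component is $w^{-1}R^-_{w\mu}$. Lemma 4 identifies its covering with the covering over $R^-_{w\mu}$. This identification is $S_n$-equivariant, because the $N_i$ are built from the diagonal action. Theorem C follows.

### Step 4: the Weyl group

Let $x$ be imaginary. Every $N_i$ is then defined, invertible and continuous in $x$. It sends an eigenline at $(x,\mu,C)$ to the unique eigenline at $(s_ix,s_i\mu,C)$ with the same character of $\mathcal A(C)$.

By this uniqueness, the maps on eigenlines satisfy the relations of $W$. They commute with $S_n$ and with transport in $C$. This proves Theorem B(2). By continuity, the permutation of labels induced by $s_i$ is independent of $x$. It remains to compute it.

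First let $n=1$. Take $x=\sqrt{-1}\,\chi'/\tau$, with $\chi'$ on the segment from $\chi$ to $\chi^i$. By Lemma 1 and (F4), the eigenlines extend continuously to $\tau=0$, where they are those of $\mathcal A_{\chi'}$ on $V(\lambda)_\mu$. In particular, along the ray $\chi'=\chi^i$, the line labelled $b$ tends to the line $L_b$ obtained by the transport in (F4).

This ray is fixed by $s_i$. On it $x_i=0$, so $N_i$ does not depend on $\tau$. Letting $\tau\to0$ gives
$$L_{s_ib}=N_iL_b.$$

The Casimir of $\mathfrak{sl}_2(\alpha_i)$ commutes with $\mathcal A_{\chi^i}$ and preserves weights. So $L_b$ lies in a single isotypic component for $\mathfrak{sl}_2(\alpha_i)$. On the weight-$\mu$ part of that component, $N_i$ is a nonzero multiple of $f_i^{\mu_i}$ if $\mu_i\ge0$, and of $e_i^{-\mu_i}$ if $\mu_i\le0$. By the definition of the crystal operators in (F4), $s_i$ acts by Kashiwara's formula.

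For general $n$, we compute at $\gamma(0)$. There $N_i$ acts only on the factor $L$ in (7). So it induces Kashiwara's action on $\bigsqcup_\lambda X_\lambda\times B(\lambda)$. By Lemma 8, the identification of this set with $B$ is the crystal isomorphism $\Psi$. Hence $W$ acts on $B$ by Kashiwara's action. This completes the proof of Theorem B. ∎

## 7. Opers: proof of Theorem D

Let $d_l$ be the exponents of $\mathfrak g$. An oper has a unique canonical form $\partial_u+p_{-1}+\sum_l v_l(u)p_l$. At a regular singularity $z_j$, write
$$v_l(u)=\sum_{k\ge0}c^{(j)}_{l,k}\,(u-z_j)^{k-d_l-1}.$$
Fixing the residue means fixing the coefficients $c^{(j)}_{l,0}$. We quote two facts.

**(O1)** ([F, Theorem 2.7], [FG].) The algebra $\mathcal A(0,z_1,\dots,z_n)$ is the ring of functions on opers with regular singularities at $0,z_1,\dots,z_n,\infty$. The central character of a tensor factor determines the residue at its point. The diagonal central character determines the residue at $\infty$. If the factor at $z_j$ is $V(\lambda_j)$, then the no-monodromy equations at $z_j$ act by zero. This last statement is local: the equations annihilate the Weyl module induced from $V(\lambda_j)$.

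**(O2)** ([FFRy, §2 and Corollary 2].) The no-monodromy equations at $z_j$ are homogeneous polynomials in the $c^{(j)}_{l,k}$, $k\ge1$, for the grading $\deg c^{(j)}_{l,k}=k$. After setting $c^{(j)}_{l,k}=0$ for $k>d_l$, they define a quotient of $\mathbb C[c^{(j)}_{l,k}:1\le k\le d_l]$ of dimension $\dim V(\lambda_j)$.

The module $Y_\theta$ has the central character of $M(\theta)$. By (O1), the action of $\mathcal A(0,z)$ through $\psi_{\theta,\eta}$ factors through $\mathcal O(\mathrm{Op}_\theta(z))$. Choose $\eta$ as in Proposition 2. We obtain a cyclic module of dimension $\dim V$ over this ring.

We bound the dimension of the ring by the leading-term method of [FFRy]. The regular singularity conditions say that $u^{d_l+1}v_l(u)$ is a rational function on $\mathbb P^1$ with poles only at the $z_j$, of order at most $d_l+1$. The residue at $0$ prescribes its value at $0$. So $v_l$ is determined by its polar parts at the $z_j$, and these can be arbitrary.

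After fixing the residues at the $z_j$, the coefficients $c^{(j)}_{l,k}$ with $1\le k\le d_l$ are therefore free coordinates. For $k>d_l$, the coefficient $c^{(j)}_{l,k}$ is an affine-linear function of coordinates with the same index $l$. Its degree is thus at most $d_l<k$.

It follows that the associated graded of the no-monodromy ideal contains the equations of (O2) for each $j$. These involve disjoint sets of variables, so
$$\dim\mathcal O(\mathrm{Op}_\theta(z))\le\prod_j\dim V(\lambda_j)=\dim V.$$

Our cyclic module is therefore free of rank one, and equality holds. By triangularity, $\psi_{\theta,\eta}$ and $\psi_\theta$ have the same joint eigenvalues with the same algebraic multiplicities. This proves Theorem D. ∎

**Corollary.** Let $x=\sqrt{-1}\,\nu$ with $\nu\in\mathfrak h_{\mathbb R}$ regular, of any size, and let $|z_j|=1$ for all $j$. The points of $\mathrm{Op}_\theta(z)$ whose residue at $\infty$ corresponds to the central character of $M(\theta+\mu)$ are reduced and are in bijection with $B_\mu$.

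*Proof.* Suppose $\theta+\mu'+\rho=w(\theta+\mu+\rho)$ for a weight $\mu'$ of $V$. Comparing imaginary parts gives $w\nu=\nu$, so $w=1$ and $\mu'=\mu$. By Theorem D, the opers in question are exactly the eigenvalues on $V_\mu$, with multiplicity. Now apply Theorem B. ∎
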